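# CONNES FUSION WITHOUT RATIONALITY

Claude

*Autonomous unpublished manuscript*

## Fusion of $C_1$-cofinite unitary modules using bounded operators

**CONTENTS**

1. Introduction.

CHAPTER I. FIELDS AND CURVES.

2. The net and its fields.
3. Curves and blocks.
4. The theorems of Henriques–Tener and Huang.

CHAPTER II. INTEGRATION OF COFINITE MODULES.

5. Bounded operators attached to a dent.
6. The representation $H_M$.
7. Point vectors in $H_M$.

CHAPTER III. CONNES FUSION.

8. The Ward identity.
9. Finite energy vectors of a fusion.
10. The transport formula.

CHAPTER IV. THE INDEX AND THE FUSION RULES.

11. Finiteness of the index.
12. The general fusion rules.
13. Associativity and braiding.

References.

**1. Introduction.** Wassermann [27] proved that Connes fusion of positive energy representations of $LSU(N)$ obeys the Verlinde rules, so that it agrees with the algebraic fusion of the underlying modules. Loke [17], Toledano Laredo [26], Gui ([8], [9]) and Tener [25] carried this comparison over to other families of rational models. The most general form so far is in [23]. It applies to every strongly rational unitary vertex operator algebra. In the unitary setting nothing is gained by assuming only rationality or only $C_2$-cofiniteness, since each implies the other [2]. Outside the rational case there are computations in particular models, such as [19], and a programme proposed in [25].

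We prove the comparison with no rationality or finite generation hypothesis on the vertex algebra $V$. The only finiteness condition concerns the modules being fused. A module $M$ is *$C_1$-cofinite* if the span $C_1(M)$ of the vectors $v_{(-1)}a$, with $v\in V$ of positive weight and $a\in M$, has finite codimension. This is the condition under which Huang [16] constructs the algebraic tensor category.

**Main Theorem.** *Let $\mathcal A$ be a conformal net and $V$ its unitary vertex operator algebra. Let $M$ and $N$ be $C_1$-cofinite unitary $V$-modules.*

(1) *The fields of $M$ integrate to a representation of $\mathcal A$ on the completion $H_M$, and ${\rm Hom}_{\mathcal A}(H_M,H_N)={\rm Hom}_V(M,N)$.*

(2) *$H_M$ has finite index. Its conjugate is $H_{M'}$, where $M'$ is the contragredient module.*

(3) *The algebraic fusion product $M\boxtimes N$ is unitarisable and $H_M\boxtimes H_N\cong H_{M\boxtimes N}$.*

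(4) *These isomorphisms can be chosen to make $M\mapsto H_M$ a braided tensor functor.*

By [12] and [14], the vertex algebras of conformal nets are exactly the simple unitary vertex operator algebras that are strongly local in the sense of [1]. According to [29], every simple unitary vertex operator algebra is strongly local.

For the affine algebra of $SU(N)$ at level $\ell$, part (3) and the algebraic Verlinde formula give the fusion rules of [27]. The theorem applies equally to Virasoro, $W$-algebra, coset and orbifold theories, whether or not they are rational. It also has a purely algebraic consequence: the $C_1$-cofinite unitary modules form a rigid semisimple braided tensor category. Here is an outline of the proof.

**Bounded intertwiners.** Cut a dent in the unit disc and insert a vector $a\in M$ in the piece removed. This should give an operator $x_a:H_0\to H_M$. The product $x_a^*x_a$ involves only the vacuum sector, where a theorem of Henriques and Tener [13] shows that it is bounded. The operators $x_a$ then induce the representation $H_M$.

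**Connes fusion.** Two disjoint dents give vectors $\beta(a,b)$ spanning a dense subspace of $H_M\boxtimes H_N$. They satisfy the Ward identities. Hence the fusion has finite-dimensional energy spaces, and its finite energy module is a quotient of $M\boxtimes N$. A transport formula expresses the inner products of these vectors through the vacuum channel.

**The index.** The number of irreducible summands of $H_M^{\boxtimes n}$ grows at most exponentially. A vanishing statistics parameter would give $n!$ independent braids. This forces the index to be finite, so the vacuum occurs in $H_{M'}\boxtimes H_M$.

**The fusion rules.** The transport formula and this copy of the vacuum show that the quotient map has no kernel.

**Discussion.** Insertions in partially thin annuli, and their use in fusion, come from Tener's work [25]. Transport formulas originate in [27] and were developed in [8] and [25]. The counting in section 9 is a Hilbert space form of an argument of Nahm [22] and Miyamoto [21]. Section 11 combines the left inverses of Doplicher, Haag and Roberts [3] with the idea of Etingof and Penneys [4] that moderate growth forces rigidity. McRae [20] has applied that idea to vertex algebras.

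We do not prove that every finite index representation is $C_1$-cofinite. For strongly rational $V$ this is part of [23], as is the unitarity of all simple modules; those two statements are not reproved here.

## CHAPTER I. FIELDS AND CURVES.

**2. The net and its fields.** We assume $V\ne\mathbb C\Omega$. Let $H_0$ be its completion, $H_0^\infty$ the smooth vectors for $L_0$, and $\Theta$ the PCT operator. Intervals are open and not dense, and $I'$ is the interior of the complement of $I$. Inner products are linear in the first variable. Modules have finite-dimensional weight spaces, and $p_n$ is the projection onto weight $n$.

We shorten "$C_1$-cofinite and unitary" to *cofinite* and put $\delta(M)=\dim M/C_1(M)$. This number is additive, and it is positive if $M\ne0$. So a cofinite module is an orthogonal sum of at most $\delta(M)$ simple ones. Its contragredient is isomorphic to its complex conjugate and is therefore cofinite.

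A *test section* is a finite sum $s=\sum v_i\otimes g_i(w)\,dw$ with $v_i\in V$ and $g_i\in C^\infty(S^1)$. For a unitary module $M$ and $a\in M$ put
$$Y_M(s)a=\sum_i\frac1{2\pi i}\oint Y_M(v_i,w)a\;g_i(w)\,dw .$$
This converges in norm, because the commutator formula bounds $\|v_{(n)}a\|$ polynomially in $n$. Unitarity gives an antilinear involution $s\mapsto s^\dagger$, preserving supports, with $(Y_M(s)a,b)=(a,Y_M(s^\dagger)b)$.

A representation of $\mathcal A$ is a compatible family of normal representations $\pi_I$ on a separable Hilbert space $K$. We use the following facts.

(a) $Y(s)$ acts on $H_0^\infty$, continuously in the $g_i$ and in the vector. If $s$ is supported in $I$, its closure is affiliated with $\mathcal A(I)$ [1, §6].

(b) The $\mathcal A(I)$ are type III factors satisfying Haag duality and additivity. Their modular groups for $\Omega$ are Möbius flows. The modular conjugation for the upper semicircle is $\Theta$ ([10]; [1, §8 and Appendix B]).

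(c) Every representation carries a projective representation $U$ of the universal cover of ${\rm Diff}(S^1)$. It is generated by the images of the localised diffeomorphisms, and it implements their action on the net [11]. The rotation generator $L_0$ commutes with all morphisms and is positive [28]. In the vacuum representation, $U$ preserves $H_0^\infty$ [7].

(d) Say that $K$ has *finite type* if the spectral projections $e_E$ of $L_0$ for $[0,E]$ have finite rank. Then its finite energy vectors form a unitary module $K^0$, whose smeared fields are the images under $\pi_I$ of those of $V$ [12, Theorem C].

If $T$ is a closed operator affiliated with $\mathcal A(I)$, then $\pi_I(T)$ is defined by polar decomposition. It satisfies $uT\subset\pi_I(T)u$ for $u\in{\rm Hom}_{\mathcal A(I)}(H_0,K)$. For $M=K^0$, fact (d) gives
$$\pi_I(Y(s)^*)\,a=Y_M(s^\dagger)a\qquad(a\in M,\ {\rm supp}\,s\subset I).\tag{1}$$

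We also need fields in representations not yet known to have finite type. Call $\xi\in K$ *tame* if every point of $S^1$ lies in an interval $I$ for which $\xi$ is a finite sum $\sum u_j\zeta_j$, with $u_j\in{\rm Hom}_{\mathcal A(I)}(H_0,K)$ and $\zeta_j\in H_0^\infty$. For $s$ supported in such an interval set
$$Y(s)\xi=\pi_I\big(\overline{Y(s)}\big)\xi=\sum u_jY(s)\zeta_j .$$
The first expression involves no choices, and the second is linear and continuous in $s$. A partition of unity therefore defines $Y(s)\xi$ for every $s$. Tame vectors form a $U$-invariant subspace on which $(Y(s)\xi,\eta)=(\xi,Y(s^\dagger)\eta)$.

**3. Curves and blocks.** Let $\mathcal V$ be the vertex algebra bundle on the Riemann sphere [6, Chapter 6]. By a *section* we mean a meromorphic $\mathcal V$-valued one-form of bounded weight. When a module is placed at a point, a section $\sigma$ acts on it by residues; we write $a\mapsto\sigma a$. Unless stated otherwise, the local coordinate is $w-q$ at a finite point $q$ and $1/w$ at $\infty$.

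A *curve* is a smooth embedding $\varphi$ of $S^1$ in the sphere. Its *inside* is the open disc on its left. The transition functions of $\mathcal V$ depend only on jets, so a section with no pole on $\varphi$ pulls back to a test section $\varphi^*\sigma$. Test sections likewise pull back under $\gamma\in{\rm Diff}(S^1)$, and on tame vectors
$$Y(\gamma^*s)=U(\gamma)^*Y(s)U(\gamma).\tag{2}$$
On $H_0^\infty$ this follows by integrating
$$[L_m,Y(v,w)]=\sum_{j\ge-1}\binom{m+1}{j+1}w^{m-j}Y(L_jv,w)$$
along one-parameter subgroups, as in [1, §6]. It passes to tame vectors by their definition.

Let $\iota(w)=1/\bar w$. The inside of $\iota\varphi=\iota\circ\varphi$ is the reflection of the outside of $\varphi$. Antiholomorphic maps act on $\mathcal V$ through $\Theta$ [14, §2.3]. Thus $\dagger$ extends to sections, reflecting their poles, and $(\varphi^*\sigma)^\dagger=(\iota\varphi)^*\sigma^\dagger$. For a unitary module there is a corresponding antilinear bijection $a\mapsto a^\dagger$, from $M$ at $q$ to $M'$ at $\iota q$, with $(\sigma^\dagger a)^\dagger=-\sigma a^\dagger$.

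Place modules $M_i$ at distinct points $q_i$. A *block* is a linear form on $\bigotimes M_i$ that vanishes on the range of each section with poles only at the $q_i$. We need two standard facts [6, Chapters 9–10].

(B1) The blocks for $N$ at $0$, $M$ at $z>0$ and $W'$ at $\infty$ are the values at $z$ of the intertwining operators from $M\otimes N$ to $W$.

(B2) If $M$ is simple, the blocks for $M$, $M'$ and any number of copies of $V$ form a one-dimensional space.

For unitary modules, (B1) assigns to each intertwining operator $\mathcal Y$ an adjoint $\mathcal Y^\dagger$ from $M'\otimes W$ to $N$, with
$$(\mathcal Y^\dagger(a^\dagger,1/z)c,b)=(c,\mathcal Y(a,z)b).$$

Suppose now that the $q_i$ lie inside $\varphi$. An *inner block for $\varphi$* is a linear map $\beta$ from $\bigotimes M_i$ to the tame vectors of a representation such that
$$Y(\varphi^*\sigma)\beta(m)=\beta(\sigma m)$$
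whenever the poles of $\sigma$ on or inside $\varphi$ are among the $q_i$.

**Gluing lemma.** *If $\beta$ and $\beta'$ are inner blocks for $\varphi$ and $\iota\varphi$ with values in the same representation, then $m\otimes m'^\dagger\mapsto(\beta(m),\beta'(m'))$ is a block.*

**Proof.** We have
$$(\beta(\sigma m),\beta'(m'))=(\beta(m),Y((\iota\varphi)^*\sigma^\dagger)\beta'(m'))=(\beta(m),\beta'(\sigma^\dagger m')).\qquad\square$$

Write $\varphi=F\circ\gamma$, where $F$ is a Riemann map from the unit disc onto the inside of $\varphi$ and $\gamma\in{\rm Diff}(S^1)$. For $v\in V$ placed at $q$ inside $\varphi$, define the *point vector*
$$|v,q\rangle_\varphi=U(\gamma)^*e^{F^{-1}(q)L_{-1}}\tilde v,\tag{3}$$
where $\tilde v$ is $v$ written in the coordinate $F^{-1}-F^{-1}(q)$. Define $|v_1,q_1;v_2,q_2\rangle_\varphi$ in the same way from $Y(\tilde v_1,\cdot)Y(\tilde v_2,\cdot)\Omega$.

These are smooth vectors, determined up to a phase depending only on $\varphi$. By (2) and the Jacobi identity they are inner blocks. For fixed $q$ the vectors (3) are dense. They are holomorphic in $q$, with derivative $|L_{-1}v,q\rangle_\varphi$. Put $\Omega_\varphi=U(\gamma)^*\Omega$. The boundary value of (3) on $\varphi$, as a distribution, is $s\mapsto Y(s)\Omega_\varphi$. This is clear for the unit circle and follows in general from (2).

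The sign $\doteq$ means equality up to a non-zero constant independent of the vectors involved.

**4. The theorems of Henriques–Tener and Huang.** Our analytic input concerns the vacuum sector alone.

**Theorem A** ([13, Theorem A and Appendix A]; [12, Lemma 4.15]). *Let $\varphi_1,\varphi_2$ be curves whose closed insides lie in the closed inside of $\varphi$.*

(1) *The map $|v,q\rangle_{\varphi_1}\mapsto|v,q\rangle_\varphi$ extends to a bounded injective operator on $H_0$.*

(2) *If the closed insides of $\varphi_1$ and $\varphi_2$ are disjoint, there is a bounded operator $\mathcal P:H_0\otimes H_0\to H_0$ with*
$$\mathcal P(|v_1,q_1\rangle_{\varphi_1}\otimes|v_2,q_2\rangle_{\varphi_2})=|v_1,q_1;v_2,q_2\rangle_\varphi .$$
*If moreover $\varphi_2=\varphi$ on $I$, each operator $\mathcal P(\zeta\otimes\cdot)$ commutes with $\mathcal A(I)$.*

The last assertion is the defining property of $\mathcal P$ in [13], applied to an element of $\mathcal A(I)$ inserted along the common arc.

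**Theorem B** ([15], [16]). *The $C_1$-cofinite grading-restricted generalised $V$-modules form a braided tensor category. The product $M\boxtimes N$ carries a universal, possibly logarithmic, intertwining operator $\mathcal Y_\boxtimes$. Matrix coefficients of products of intertwining operators converge absolutely for $|z_1|>|z_2|>0$, and those of iterates for $|z_2|>|z_1-z_2|>0$. For $z_1>z_2>z_1-z_2>0$ and $t>0$, the associator and the braiding $c$ are characterised by*
$$\mathcal Y_\boxtimes(a,z_1)\mathcal Y_\boxtimes(b,z_2)\mapsto\mathcal Y_\boxtimes(\mathcal Y_\boxtimes(a,z_1-z_2)b,z_2),\qquad \mathcal Y_\boxtimes(a,t)b\mapsto e^{tL_{-1}}\mathcal Y_\boxtimes(b,e^{i\pi}t)a .$$

Let $M$ be simple and cofinite. By (B2) there is a non-zero intertwining operator $\mathcal E$ from $M'\otimes M$ to $V$, unique up to a scalar. The series $\sum_n\|p_n\mathcal E(m,t)a\|^2$ is a matrix coefficient of the product of $\mathcal E^\dagger$ and $\mathcal E$, so it converges for $0<t<1$. By homogeneity,
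$$\|p_n\mathcal E(m,t)a\|=O(t_1^{\,n})\qquad\text{whenever }t_1>t>0.\tag{4}$$

## CHAPTER II. INTEGRATION OF COFINITE MODULES.

**5. Bounded operators attached to a dent.** We say that $\varphi_0$ is *$\varphi$ dented along the interval $J$* if $\varphi_0=\varphi$ off $J$ and $\varphi_0(J)$ lies inside $\varphi$. The open region $\Delta$ between the two curves is the *dent*. If $\varphi$ is the unit circle, the *double dent* $\widehat\Delta=\Delta\cup J\cup\iota\Delta$ is a simply connected domain.

**Proposition.** *Let $M$ be simple and cofinite, with completion $H$. Let $\varphi_0$ be the unit circle dented along $J$, with $0$ in the dent, and put $\Omega_0=\Omega_{\varphi_0}$. There are bounded operators $x_a:H_0\to H$, linear in $a\in M$, such that*

(i) *$x_b^*x_a\in\mathcal A(J)$;*

(ii) *$x_a\Omega_0=a$, and $x_aY(s)\Omega_0=Y_M(s)a$ when $s$ is supported in $J'$.*

**Proof.** Fix $p$ inside $\varphi_0$ and define $x_a$ on a dense subspace by
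$$x_a|v,p\rangle_{\varphi_0}=Y_M(v,p)a .$$
The right hand side lies in $H$ because $0<|p|<1$. The form
$$(Y_M(v,p)a,\;Y_M(v',p)b)\tag{5}$$
is a correlation function of the module $M$. It is a non-zero block for $M,M',V,V$ at $0,\infty,p,\iota p$. We construct a second such block in the vacuum sector.

Choose a univalent map $F$ from the closed unit disc into $\widehat\Delta$ with $F(0)=0$ and $F(t)=\infty$ for some $0<t<1$. Let $\varphi_1=F|_{S^1}$. Put $\psi(a,b)=\mathcal E(b^\dagger,t)a$, where both arguments are written in the coordinates given by $F^{-1}$. By (4) this is a smooth vector. By the Jacobi identity, $\psi$ is an inner block for $\varphi_1$.

Apply Theorem A to $\varphi_1$ and $\varphi_0$ inside $\iota\varphi_0$. The curves $\varphi_0$ and $\iota\varphi_0$ agree on $J'$, so $\mathcal P(\zeta\otimes\cdot)\in\mathcal A(J)$. Set
$$\lambda(\zeta,v,v')=\big(\mathcal P(\zeta\otimes|v,p\rangle_{\varphi_0}),\;|v',p\rangle_{\varphi_0}\big).$$
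For $\zeta\in V$, and $\sigma$ with poles only at $0,p,\iota p$, the gluing lemma gives
$$\lambda(Y(\varphi_1^*\sigma)\zeta,v,v')+\lambda(\zeta,\sigma v,v')=\lambda(\zeta,v,\sigma^\dagger v').$$
By continuity this holds for all smooth $\zeta$.

It also holds if $\sigma$ has a further pole at $\infty$. Indeed $0$ and $\infty$ both lie inside $\varphi_1$. By Runge's theorem in the coordinate $1/w$, the principal part at $\infty$ is a limit of sections with poles only at $0$, uniformly near the closed outside of $\varphi_1$. All three terms are continuous under this limit.

Taking $\zeta=\psi(a,b)$ shows that $\lambda(\psi(a,b),v,v')$ is a block. It is non-zero, since $\mathcal P(\cdot\otimes\Omega_0)$ is injective. By (B2) it is proportional to (5). Hence $x_a$ is bounded and $x_b^*x_a\doteq\mathcal P(\psi(a,b)\otimes\cdot)$, which proves (i).

Clearly $x_a\Omega_0=a$. The functions $(x_a|v,q\rangle_{\varphi_0},b)$ and $(Y_M(v,q)a,b)$ have the same Taylor series at $q=p$, so they agree inside $\varphi_0$. Their boundary values along $J'$ give (ii). $\square$

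**6. The representation $H_M$.**

**Theorem.** *The completion of a cofinite module $M$ carries a unique representation $H_M$ satisfying* (1). *It has finite type and $H_M^0=M$. Moreover ${\rm Hom}_{\mathcal A}(H_M,H_N)={\rm Hom}_V(M,N)$. If $K$ has finite type and $K^0$ is cofinite, then $K=H_{K^0}$.*

**Proof.** We may take $M$ simple, with completion $H$. Given $I$, choose a dent along $I'$ containing $0$. The positive matrices $(x_{a_j}^*x_{a_i})$ commute with $\mathcal A(I)$. Therefore
$$\pi_I(y)\sum x_{a_i}\zeta_i=\sum x_{a_i}y\zeta_i$$
defines a normal representation of $\mathcal A(I)$ on the closed span of the ranges of the $x_a$. This span contains $M$, so it is $H$. Property (ii) gives (1).

We claim the following. *Let $\pi'$ be a normal representation of $\mathcal A(I)$ on $K$. Let $T:H\to K$ be bounded, with $\pi'(Y(s)^*)Ta=TY_M(s^\dagger)a$ for $a\in M$ and ${\rm supp}\,s\subset I$. Then $T$ intertwines $\pi_I$ and $\pi'$.*

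We use a core argument as in [1, §8]. The vectors $Y(s)\Omega$ with ${\rm supp}\,s\subset I$ form a dense subspace invariant under the modular group. The Tomita operator sends $Y(s)\Omega$ to $Y(s^\dagger)\Omega$, so this subspace is a core for it. By (2) the same is true with $\Omega_0$ in place of $\Omega$.

For $u\in{\rm Hom}_{\mathcal A(I)}(H_0,K)$ we have
$$(Tx_aY(s^\dagger)\Omega_0,u\Omega_0)=(Ta,uY(s)\Omega_0).$$
Passing to the limit in the graph norm gives, for $y\in\mathcal A(I)$,
$$(Tx_ay^*\Omega_0,u\Omega_0)=(Ta,uy\Omega_0)=(\pi'(y^*)Ta,u\Omega_0).$$
The vectors $u\Omega_0$ are total in $K$. So $Tx_a$ intertwines $\mathcal A(I)$ for each $a$, and the claim follows.

With $T=1$, the claim proves uniqueness and shows that $\pi_I$ restricts to $\pi_{I_1}$ for $I_1\subset I$. Together with (d) it gives the last assertion of the theorem. It also shows that module maps, which are bounded by Schur's lemma, extend to morphisms.

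The smeared Virasoro field of a real vector field is essentially self-adjoint on $M$ [7]. By (1), the representation $U$ on $H_M$ is therefore the one obtained by integrating the Virasoro algebra on $M$. So the two operators $L_0$ agree, and $H_M^0=M$. Finally, a morphism commutes with $L_0$ and with each $\pi_I(Y(s)^*)$, so it restricts to a module map. $\square$

This proves part (1) of the Main Theorem.

The conjugate representation $\overline{H_M}$ acts on the conjugate Hilbert space by $y\mapsto\overline{\pi(\Theta y\Theta)}$. It satisfies (1) for the conjugate module. Hence $\overline{H_M}\cong H_{M'}$.

**7. Point vectors in $H_M$.** Let $M$ be simple and cofinite. Each $a=x_a\Omega_0$ is tame, with $Y(s)a=Y_M(s)a$. Define $|a,q\rangle_\varphi\in H_M$ by formula (3). Another choice of Riemann map changes these vectors by a common scalar. Taking $F(0)=q$ and using (2), we see that they are tame, are dense for fixed $q$, and form an inner block. They are holomorphic in $q$, with derivative $|L_{-1}a,q\rangle_\varphi$.

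**Proposition.** (1) *Every inner block $M\to H_M$ for $\varphi$, with $M$ placed at $q$, is a multiple of $|\cdot,q\rangle_\varphi$.*

(2) *Let $\varphi_0$ be $\varphi$ dented along $J$, with $q$ in the dent. For $a\in M$ there is a unique $x_a\in{\rm Hom}_{\mathcal A(J')}(H_0,H_M)$ such that $x_a\Omega_{\varphi_0}=|a,q\rangle_\varphi$.*

**Proof.** (1) Pair the inner block with the dense family $|b,q'\rangle_{\iota\varphi}$. Then apply the gluing lemma and (B2).

(2) Write $\varphi=F\circ\gamma$ with $F(0)=q$. Then $F^{-1}\circ\varphi_0\circ\gamma^{-1}$ is the unit circle dented along $\gamma(J)$, with $0$ in the dent. Conjugating the operators of section 5 by $U(\gamma)^*$ gives $x_a$, up to a phase and the change of coordinate on $M$. Uniqueness holds because $\Omega_{\varphi_0}$ is cyclic for $\mathcal A(J')$. $\square$

## CHAPTER III. CONNES FUSION.

**8. The Ward identity.** We recall the properties of Connes fusion that we need ([27, §§30, 33]; [8, §§2–3]). Fix complementary intervals $I_+,I_-$ and intervals $J_\pm\subset I_\pm$. The fusion $H\boxtimes K$ of two representations is a representation. Intertwiners $x\in{\rm Hom}_{\mathcal A(J_+')}(H_0,H)$ and $y\in{\rm Hom}_{\mathcal A(J_-')}(H_0,K)$ give operators
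$$L(x)\in{\rm Hom}_{\mathcal A(J_+')}(K,H\boxtimes K),\qquad R(y)\in{\rm Hom}_{\mathcal A(J_-')}(H,H\boxtimes K).$$
They are natural in $H$ and $K$ and satisfy
$$L(x)y=R(y)x,\qquad L(x_1)^*L(x_2)=\pi_K(x_1^*x_2).$$
The ranges of the $R(y)$ span a dense subspace.

If $H=H_0$, then $L(x)=\pi_K(x)$ and $R(y)=y$; the case $K=H_0$ is symmetric. The associator carries $L(x)R(y)$ to $R(y)L(x)$. When $I_\pm$ are semicircles, the braiding $\varsigma$ is given by
$$\varsigma L(x)=rR(r^{-1}xr)r^{-1},\qquad r=e^{i\pi L_0}.$$
Up to equivalence the resulting category does not depend on $I_\pm$, and it is the category of localised endomorphisms [8, §6].

Now let $\varphi_0$ be obtained from a curve $\varphi$ by two dents $\Delta_\pm$ along $J_\pm$, with disjoint closures. Let $\varphi_\pm$ be $\varphi$ with only $\Delta_\pm$ removed, and put $\Omega_0=\Omega_{\varphi_0}$. Place simple cofinite modules $M$ and $N$ at $q_+\in\Delta_+$ and $q_-\in\Delta_-$. Section 7 provides intertwiners with
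$$x_a\Omega_0=|a,q_+\rangle_{\varphi_-},\qquad y_b\Omega_0=|b,q_-\rangle_{\varphi_+}.$$

**Lemma (Ward identity).** *The map*
$$\beta(a,b)=L(x_a)y_b\Omega_0=R(y_b)x_a\Omega_0$$
*is an inner block for $\varphi$. Its range spans a dense subspace of $H_M\boxtimes H_N$.*

**Proof.** The first expression is tame at the points of $J_+'$, and the second at the points of $J_-'$. These intervals cover the circle.

Choose a partition of unity $\chi_++\chi_-=1$ with $\chi_\pm$ supported in $J_\mp'$. Let $\sigma$ have no poles on or inside $\varphi$ other than $q_\pm$. Put $g_\pm=\chi_\pm\varphi^*\sigma$ and $h_\pm=\chi_\pm\varphi_0^*\sigma$. Then $\varphi_-^*\sigma=g_++h_-$ and $\varphi_+^*\sigma=h_++g_-$. Since point vectors are inner blocks,
$$\begin{aligned}
Y(g_+)\beta(a,b)&=R(y_b)Y(g_+)x_a\Omega_0=\beta(\sigma a,b)-R(y_b)x_aY(h_-)\Omega_0,\\
Y(g_-)\beta(a,b)&=L(x_a)Y(g_-)y_b\Omega_0=\beta(a,\sigma b)-L(x_a)y_bY(h_+)\Omega_0 .
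\end{aligned}$$
The last two terms add up to $-L(x_a)y_bY(\varphi_0^*\sigma)\Omega_0$. This vanishes, because $\sigma$ has no pole inside $\varphi_0$.

The vectors $y_b\Omega_0$ are dense, so the closed span contains $L(x_a)H_N$. It therefore contains $L(x_a)y\Omega_0=R(y)x_a\Omega_0$ for every intertwiner $y$. Since the $x_a\Omega_0$ are dense, it contains the range of every $R(y)$. $\square$

**Corollary.** *Let $N$ be simple and cofinite.*

(1) *Let $\varphi_+$ be $\varphi$ dented along $J_+$, and let $B\in\mathcal A(J_+)$ satisfy $B\Omega_{\varphi_+}=\Omega_\varphi$. Then $B$ is injective in every representation, and $B|b,q\rangle_{\varphi_+}\doteq|b,q\rangle_\varphi$ for all $b\in N$ and all $q$ inside $\varphi_+$. Up to a scalar, $B$ is unchanged if both curves are given the same second dent.*

(2) *If the closed disc of radius $t$ about $q$ lies inside $\varphi$, then $\||b,q\rangle_\varphi\|\le Ct^{-n}\|b\|$ for $b\in N$ of weight $n$.*

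**Proof.** (1) Choose a second dent containing $q$, and apply the lemma with $M=V$ and $a=\Omega$. Then $b\mapsto x_\Omega|b,q\rangle_{\varphi_+}$ is a non-zero inner block. By section 7 it is proportional to $|b,q\rangle_\varphi$. Comparing Taylor series extends this to all $q$, with the same constant.

The case $N=V$ shows that $x_\Omega\doteq B$, which gives the last assertion. It also identifies $B$ with a multiple of the injective operator of Theorem A(1). Thus the kernel projection of $B$ in $\mathcal A(J_+)$ is zero.

(2) The circle $w\mapsto q+tw$ is obtained from $\varphi$ by two successive dents. The intermediate curve follows this circle on one arc and $\varphi$ on another. The point vectors of the circle at $q$ are $t^{-L_0}b$. Now apply (1) twice. $\square$

**9. Finite energy vectors of a fusion.** From now on $\varphi$ is the unit circle, $I_\pm$ are the right and left semicircles, $q_+=z=0.9$ and $q_-=0$. The dent $\Delta_+$ lies in ${\rm Re}\,w>0.6$ and contains the part of the open disc with ${\rm Re}\,w\ge0.62$. The dent $\Delta_-$ is a narrow neighbourhood of the segment $(-1,0]$ and lies in ${\rm Re}\,w<0.04$. The numbers serve only to make certain discs fit.

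**Theorem.** *Let $M$ and $N$ be simple and cofinite, and let $Z=H_M\boxtimes H_N$. Then $Z$ has finite type and*
$$\delta(Z^0)\le\delta(M)\delta(N).$$
*There is an intertwining operator $\mu$ from $M\otimes N$ to $Z^0$ with $\mu(a,z)b=\beta(a,b)$. The corresponding morphism $\mu:M\boxtimes N\to Z^0$ is surjective.*

**Proof.** For $v$ of weight $d\ge1$, consider the sections $\sigma_1=v\otimes(w-z)^{-1}dw$ and $\sigma_2=v\otimes w^{-1}dw$. Modulo terms of smaller total weight,
$$\sigma_1(a\otimes b)\equiv v_{(-1)}a\otimes b,\qquad\sigma_2(a\otimes b)\equiv a\otimes v_{(-1)}b .$$
Let $M_1$ and $N_1$ be graded complements of $C_1(M)$ and $C_1(N)$. By induction on the weight, $M\otimes N$ is spanned by $M_1\otimes N_1$ and the ranges of these sections. The Ward identity gives
$$\beta(M\otimes N)=\beta(M_1\otimes N_1)+\sum_{v,\,i}Y(\sigma_i)\beta(M\otimes N).\tag{6}$$
On tame vectors $Y(\sigma_1)=\sum_{k\ge0}z^kv_{(-k-1)}$ and $Y(\sigma_2)=v_{(-1)}$.

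Write $v_{(-k-1)}=Y(s)$. For tame $\xi$ and $\eta$, covariance under rotations gives
$$(e^{i\theta L_0}Y(s)\xi,\eta)=e^{i(d+k)\theta}(e^{i\theta L_0}\xi,Y(s^\dagger)\eta).$$
By uniqueness of Fourier transforms,
$$(e_EY(s)\xi,\eta)=(e_{E-d-k}\xi,Y(s^\dagger)\eta).$$
Tame vectors are dense in $Z$. So $e_Ev_{(-k-1)}\xi$ is a linear function of $e_{E-d-k}\xi$, and it vanishes if $d+k>E$.

Apply $e_E$ to (6). Only finitely many values of $k$, and a finite-dimensional space of vectors $v$, contribute. By induction on the integer part of $E$, the space $e_E\beta(M\otimes N)$ is finite-dimensional. It is dense in $e_EZ$, so $Z$ has finite type.

Now (d) applies, and (1) gives $(Y(s)\xi,c)=(\xi,Y_{Z^0}(s^\dagger)c)$ for tame $\xi$ and $c\in Z^0$. The Ward identity therefore says that $(\beta(a,b),c)$ is a block. By (B1) it defines $\mu$, which is surjective by density.

Finally suppose that $c\in Z^0$ is orthogonal to $C_1(Z^0)$. Since $k!\,v_{(-k-1)}=(L_{-1}^kv)_{(-1)}$, the vector $c$ is orthogonal to the last sum in (6). If it is also orthogonal to $\beta(M_1\otimes N_1)$, it is zero. This proves the inequality. $\square$

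By section 6 we have $Z=H_{Z^0}$, so the theorem can be iterated.

**Corollary.** *$H_M^{\boxtimes n}$ is a sum of at most $\delta(M)^n$ irreducible representations. Hence $\dim{\rm End}_{\mathcal A}(H_M^{\boxtimes n})\le\delta(M)^{2n}$.*

**10. The transport formula.** Let $\mathrm{ev}:M'\boxtimes M\to V$ be the morphism given by $\mathcal E$. We suppress associators and unit isomorphisms.

**Theorem (transport formula).** *As morphisms $M'\boxtimes M\boxtimes N\to N$,*
$$\mu^\dagger\circ(1_{M'}\boxtimes\mu)\doteq\mathrm{ev}\boxtimes1_N .$$

**Proof.** By the definition of fusion,
$$(\beta(a,b),\beta(a',b'))=(y_b\,x_{a'}^*x_a\Omega_0,\;y_{b'}\Omega_0).\tag{7}$$
Let $\tau$ be the curve equal to $\iota\varphi_0$ on $J_+$ and to $\varphi_0$ elsewhere. Its inside contains $\widehat\Delta_+$, and hence the closed disc of radius $1/4$ about $z$. Put
$$\psi_n=p_n\mathcal E(a'^\dagger,z^{-1}-z)a .$$
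Since $z^{-1}-z<1/4$, the series $\sum_n|\psi_n,z\rangle_\tau$ converges absolutely, by (4) and the corollary in section 8. We claim that
$$x_{a'}^*x_a\Omega_0\doteq\sum_n|\psi_n,z\rangle_\tau .\tag{8}$$

Pair both sides with the dense family $|v',0\rangle_{\iota\tau}$. The curve $\varphi_0$ is obtained from $\iota\varphi_-$ by the dents $\Delta_+$ and $\widehat\Delta_-$. The Ward identity for $M$ and $V$ shows that $x_{a'}|v',0\rangle_{\iota\tau}$ is an inner block for $\iota\varphi_-$. The left hand side therefore gives
$$\big(|a,z\rangle_{\varphi_-},\;x_{a'}|v',0\rangle_{\iota\tau}\big),$$
which is a block for $M,M',V$ at $z,z^{-1},\infty$. It is non-zero, because $x_a^*x_a\Omega_0\neq0$ for $a\ne0$.

By the gluing lemma and (B2),
$$(|v,z\rangle_\tau,|v',0\rangle_{\iota\tau})\doteq(e^{zL_{-1}}v,v').$$
So the right hand side gives a non-zero multiple of $(e^{zL_{-1}}\mathcal E(a'^\dagger,z^{-1}-z)a,v')$. This is a non-zero block of the same type. Now (B2) proves (8).

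Similarly, $\varphi_0$ is obtained from $\iota\varphi_+$ by the dents $\widehat\Delta_+$ and $\Delta_-$. The Ward identity for $V$ and $N$ shows that $y_b|v,z\rangle_\tau$ is an inner block for $\iota\varphi_+$. Gluing it to $|b',0\rangle_{\varphi_+}$ and using (B2), we obtain
$$(y_b|v,z\rangle_\tau,\;y_{b'}\Omega_0)\doteq(Y_N(v,z)b,b').$$
Substituting this and (8) in (7) gives
$$(\mu^\dagger(a'^\dagger,z^{-1})\mu(a,z)b,\;b')\doteq(Y_N(\mathcal E(a'^\dagger,z^{-1}-z)a,z)b,\;b').$$
Since $z^{-1}>z>z^{-1}-z>0$, the description of the associator in Theorem B completes the proof. $\square$

## CHAPTER IV. THE INDEX AND THE FUSION RULES.

**11. Finiteness of the index.** In this section $I$ is the upper semicircle, $\mathcal M=\mathcal A(I)$, and fusion is taken with respect to $I$ and $I'$. The actions of $\mathcal A(I)$ and $\mathcal A(I')$ make each representation an $\mathcal M$-bimodule. This is compatible with fusion and, by (b), with conjugation.

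The net need not be strongly additive, so a bimodule map need not be a morphism. The next lemma is a substitute for the comparison of local and global intertwiners in [10], which assumes finite index.

**Lemma.** *If $W$ is cofinite, every bimodule map $T:H_0\to H_W$ is a morphism of representations.*

**Proof.** Fix a homogeneous $c\in W$, and let $\nu$ be the conformal vector. For $s=\nu\otimes g\,dw$ consider the distribution
$$D(g)=(TY(s)\Omega,c)-(T\Omega,Y_W(s^\dagger)c).$$
By (1) it vanishes on $I$ and on $I'$, so it is supported in $\{\pm1\}$. Hence its Fourier coefficients
$$D_n=(TL_n\Omega,c)-(T\Omega,L_{-n}c)$$
are given by a polynomial in $n$ for odd $n$.

The vectors $L_n\Omega$ are mutually orthogonal with squared norms $O(|n|^3)$. The same is true of the vectors $L_{-n}c$. Bessel's inequality gives
$$\sum_n|D_n|^2(1+|n|)^{-3}<\infty .$$
The polynomial is therefore constant, and $D_1=D_{-1}$.

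Thus $(T\Omega,(L_1-L_{-1})c)=0$ for all $c$, so $T\Omega$ is fixed by the dilations of $I$. Dilations fix no vector in a non-trivial irreducible positive energy representation of the Möbius group [10, Appendix B]. Hence $T\Omega\in W$ and $L_{-1}T\Omega=0$.

It follows that $v\mapsto v_{(-1)}T\Omega$ is a module map. By section 6 it extends to a morphism. This morphism agrees with $T$ on the dense subspace $\mathcal M\Omega$. $\square$

**Theorem.** *If $M$ is simple and cofinite, then $H=H_M$ has finite index and conjugate $H_{M'}$. In particular $H_0$ occurs in $H_{M'}\boxtimes H_M$.*

**Proof.** (1) *A left inverse.* Cut the circle at an end point of $I$, so that $I=(-\infty,0)$. Represent $H$ by an endomorphism $\rho$ of $\mathfrak A=\bigcup_t\mathcal A((-\infty,t))$, localised in a bounded subinterval of $I$.

Choose unitaries $u_n\in\mathfrak A$ such that ${\rm Ad}\,u_n\circ\rho$ is localised in $(n,n+1)$. Let $\phi(x)$ be the weak limit of $u_nxu_n^*$ along a free ultrafilter. Then $\phi$ is unital and completely positive, and
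$$\phi(\rho(a)x\rho(b))=a\phi(x)b\qquad(a,b\in\mathfrak A).$$
Since $u_n$ commutes with $\mathcal A((0,n))$, Haag duality gives $\phi(\mathcal M)\subset\mathcal M$.

Put $u=u_1$, and let $\varepsilon=\rho(u^*)u\in{\rm End}(\rho^2)\subset\mathcal M$ be the statistics operator. The unitaries $\varepsilon_k=\rho^{k-1}(\varepsilon)$ satisfy the braid relations [5]. Set
$$\lambda=\phi(\varepsilon)=u^*\phi(u)\in\rho(\mathcal M)'\cap\mathcal M .$$

(2) *We have $\lambda\ne0$.* Let $t_0=1$ and $t_k=\varepsilon_k\cdots\varepsilon_1=\rho(t_{k-1})\varepsilon$. The braid relations give $\varepsilon_it_k=t_k\varepsilon_{i+1}$ for $i<k$. So for $j<k$,
$$t_j^*t_k=\rho(t_{k-1})\,\varepsilon\,\rho(t_j^*),\qquad\phi(t_j^*t_k)=t_{k-1}\lambda t_j^* .$$
Suppose that $\lambda=0$. Then $\phi(t_j^*t_k)=\delta_{jk}$. The map
$${\rm End}(\rho^{n-1})^{\oplus n}\to{\rm End}(\rho^n),\qquad(y_k)\mapsto\sum_{k=0}^{n-1}t_k\rho(y_k),$$
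is then injective, since $\phi(t_j^*\,\cdot\,)$ recovers $y_j$. Hence $\dim{\rm End}(\rho^n)\ge n!$. This contradicts the corollary in section 9.

(3) *A sub-bimodule of finite index.* For $a\in\mathcal M$ we have $u^*a=\rho(a)u^*$, so $\phi(u^*a)=a\lambda^*u^*$. The Schwarz inequality gives $\phi(a^*a)\ge u\lambda a^*a\lambda^*u^*$. Thus the conditional expectation $E=\rho\phi$ of $\mathcal M$ onto $\rho(\mathcal M)$ satisfies
$$E(x)\ge\lambda x\lambda^*\qquad(x\ge0).$$

Choose $t>0$ such that the spectral projection $p$ of $|\lambda|$ for $[t,\infty)$ is non-zero. Put $k=p|\lambda|^{-2}\lambda^*\in\rho(\mathcal M)'\cap\mathcal M$. Then $k\lambda=p$ and $kk^*\le t^{-2}p$. For positive $x\in p\mathcal Mp$,
$$x=k\lambda x\lambda^*k^*\le E(x)kk^*\le t^{-2}E(x)p .$$
Here $E(p)$ is a positive scalar. So $x\mapsto E(p)^{-1}E(x)p$ is an expectation onto $\rho(\mathcal M)p$ satisfying a Pimsner–Popa inequality. Such an expectation is normal and has finite index [24, §1.1]. The bimodule $pH$ therefore has finite index.

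(4) *We have $p=1$.* By [18], the bimodule $pH$ and its conjugate solve the conjugate equations. Composing with the inclusions, we obtain bimodule maps $S:H_0\to\overline H\boxtimes H$ and $\overline S:H_0\to H\boxtimes\overline H$ such that
$$(\overline S^{\,*}\boxtimes1)(1\boxtimes S)=p .$$
Since $\overline H\cong H_{M'}$, section 9 and the lemma show that $S$ and $\overline S$ are morphisms of representations. Hence so is $p$. As $H$ is irreducible, $p=1$. $\square$

This proves part (2) of the Main Theorem.

**12. The general fusion rules.**

**Theorem.** *For simple cofinite $M$ and $N$, the map $\mu:M\boxtimes N\to(H_M\boxtimes H_N)^0$ is an isomorphism.*

**Proof.** Only injectivity remains. Let $X=(H_{M'}\boxtimes H_M)^0$ and let $\mu':M'\boxtimes M\to X$ be the surjection of section 9. By section 11 there is an embedding $i:V\to X$. The transport formula for the pair $M',M$ reads
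$$\mu'^\dagger(1_M\boxtimes\mu')\doteq\mathrm{ev}'\boxtimes1_M,$$
where $\mathrm{ev}':M\boxtimes M'\to V$ is the evaluation. The vector $i\Omega$ is not orthogonal to the range of $\mu'$. So the endomorphism $\mu'^\dagger(1_M\boxtimes i)$ of $M$ is a non-zero scalar.

Put
$$f=\mu'c_{M,M'}:M\boxtimes M'\to X,\qquad\kappa=\mu'^\dagger c_{X,M}:X\boxtimes M\to M .$$
Then $f$ is surjective and $\kappa(i\boxtimes1_M)\doteq1_M$. Naturality of $c$ and the braid relation give
$$\begin{aligned}
\kappa(f\boxtimes1_M)&\doteq(\mathrm{ev}'\boxtimes1_M)(1_M\boxtimes c_{M,M'})\,c_{M\boxtimes M',M}\\
&=(\mathrm{ev}'c_{M',M}\boxtimes1_M)\,c_{M,M'\boxtimes M}\\
&=1_M\boxtimes\mathrm{ev}'c_{M',M}\;\doteq\;1_M\boxtimes\mathrm{ev}.
\end{aligned}$$

The morphism $1_M\boxtimes\mathrm{ev}\boxtimes1_N$ from $(M\boxtimes M')\boxtimes(M\boxtimes N)$ to $M\boxtimes N$ can thus be written in two ways. The second comes from the transport formula for $M,N$:
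$$(\kappa\boxtimes1_N)(f\boxtimes1_{M\boxtimes N})\doteq(1_M\boxtimes\mu^\dagger)(1_{M\boxtimes M'}\boxtimes\mu).$$
Choose $m\in M\boxtimes M'$ with $f(m)=i\Omega$, and let $k\in\ker\mu$. Apply both sides to $\mathcal Y_\boxtimes(m,z)k$. The right hand side gives zero, and the left hand side gives a non-zero multiple of $k$. So $k=0$. $\square$

By additivity this proves part (3) of the Main Theorem.

**Corollary (fusion rules).** *For cofinite $M$ and $N$,*
$$H_M\boxtimes H_N\cong\bigoplus_W N_{MN}^W\,H_W .$$
*The sum is finite, $W$ runs over the simple cofinite modules, and $N_{MN}^W$ is the dimension of the space of intertwining operators from $M\otimes N$ to $W$. Every intertwining operator from $M\otimes N$ to a $C_1$-cofinite generalised module is free of logarithms and has unitarisable image.*

**13. Associativity and braiding.** So far $\mu$ has been defined only up to a scalar. We first normalise it.

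Fix operators $B_\pm\in\mathcal A(J_\pm)$ for the dents $\Delta_\pm$, as in the corollary in section 8. They commute and are injective. By that corollary, the point vectors for $\varphi_\pm$ and $\varphi_0$ can be rescaled in each simple module so that
$$|a,q\rangle_\pm=B_\pm^{-1}e^{qL_{-1}}a,\qquad|a,q\rangle_0=(B_+B_-)^{-1}e^{qL_{-1}}a .$$
These formulas make sense for all cofinite modules and commute with module maps. The operators $x_a$ and $y_b$, and the isomorphisms $\mu$, are then natural.

We have $x_\Omega=B_+$ and $x_aB_+^{-1}\Omega=e^{zL_{-1}}a$. In particular $x_a$ does not depend on $\Delta_-$. Also
$$\mu(\Omega,z)b=b,\qquad\mu(a,z)\Omega=e^{zL_{-1}}a,$$
so $\mu$ respects the unit isomorphisms.

Comparing Taylor series at $q=0$ and at $q=z$, one weight component at a time, gives
$$L(x_a)|b,q\rangle_+=e^{qL_{-1}}\mu(a,z-q)b,\qquad R(y_b)|a,q\rangle_-=\mu(a,q)b.\tag{9}$$
Here $q$ lies inside $\varphi_+$ and $\varphi_-$ respectively, and logarithms take their principal values. The second formula shows that $\mu(a,q)b$ converges in norm for $0<q<1$. So $\mu$ satisfies the estimate (4).

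**Theorem.** *The isomorphisms $\mu$ carry the associator and braiding of Theorem B to those of Connes fusion.*

**Proof.** Let $W$ be a third cofinite module, $c\in W$ and $q=0.5$. The closed disc of radius $0.55$ about $0$ lies inside $\varphi_+$. The closed disc of radius $0.45$ about $q$ lies inside $\varphi_-$. By the corollary in section 8, the series in
$$R(y_b)|c,q\rangle_0=\sum_n|p_n\mu(c,q)b,\,0\rangle_+,\qquad L(x_a)|c,q\rangle_0=\sum_n|p_n\mu(a,z-q)c,\,q\rangle_-$$
therefore converge absolutely. To check the first equality, apply the injective operator $B_+$, which commutes with $R(y_b)$, and use (9). The second is checked in the same way with $B_-$.

Now apply $L(x_a)$ to the first equality and $R(y_b)$ to the second:
$$L(x_a)R(y_b)|c,q\rangle_0=\mu(a,z)\mu(c,q)b,\qquad R(y_b)L(x_a)|c,q\rangle_0=\mu(\mu(a,z-q)c,q)b .$$
The Connes associator identifies the left hand sides. Since $z>q>z-q>0$, the associator of Theorem B is characterised by identifying the right hand sides. So the two associators agree.

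For the braiding, replace $\Delta_-$ by $-\Delta_+$, the point $q_-$ by $-z$, and $B_-$ by $r^{-1}B_+r$. This does not affect $x_a$ or the first formula of (9). On $H_0$ we have $r^2=1$. Evaluating on $B_\pm^{-1}\Omega$ gives
$$r^{-1}x_ar=y_{r^{-1}a},\qquad r^{-1}y_br=x_{r^{-1}b},$$
and clearly $r\Omega_0=\Omega_0$. Hence
$$\begin{aligned}
\varsigma\,e^{-zL_{-1}}\mu(a,2z)b&=\varsigma L(x_a)y_b\Omega_0=rR(y_{r^{-1}a})x_{r^{-1}b}\Omega_0\\
&=re^{-zL_{-1}}\mu(r^{-1}b,2z)r^{-1}a=e^{zL_{-1}}\mu(b,2ze^{i\pi})a .
\end{aligned}$$
So $\varsigma\mu(a,t)b=e^{tL_{-1}}\mu(b,e^{i\pi}t)a$ for $t=2z$, which is the braiding of Theorem B. $\square$

This proves part (4) and completes the proof of the Main Theorem. Carrying the solutions of the conjugate equations from section 11 back to modules, we obtain the following.

**Corollary.** *The $C_1$-cofinite unitary $V$-modules form a rigid semisimple braided tensor category. It is equivalent to a full tensor subcategory of the finite index representations of $\mathcal A$.*

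## REFERENCES.

1. S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, *From vertex operator algebras to conformal nets and back*, Mem. Amer. Math. Soc. **254** (2018), no. 1213.
2. C. Dong, L. Ren, F. Xu and Y. Zhu, *The equivalence of rationality and $C_2$-cofiniteness for unitary vertex operator algebras*, arXiv:2612.44915.
3. S. Doplicher, R. Haag and J. Roberts, *Local observables and particle statistics I*, Comm. Math. Phys. **23** (1971), 199–230.
4. P. Etingof and D. Penneys, *Rigidity of non-negligible objects of moderate growth in semisimple braided categories*, arXiv:2412.17681.
5. K. Fredenhagen, K.-H. Rehren and B. Schroer, *Superselection sectors with braid group statistics and exchange algebras I*, Comm. Math. Phys. **125** (1989), 201–226.
6. E. Frenkel and D. Ben-Zvi, "Vertex algebras and algebraic curves", 2nd edition, A.M.S. 2004.
7. R. Goodman and N. Wallach, *Projective unitary positive-energy representations of ${\rm Diff}(S^1)$*, J. Funct. Anal. **63** (1985), 299–321.
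8. B. Gui, *Categorical extensions of conformal nets*, Comm. Math. Phys. **383** (2021), 763–839.
9. B. Gui, *Unbounded field operators in categorical extensions of conformal nets*, arXiv:2010.03095.
10. D. Guido and R. Longo, *The conformal spin and statistics theorem*, Comm. Math. Phys. **181** (1996), 11–35.
11. A. Henriques, *Loop groups and diffeomorphism groups of the circle as colimits*, Comm. Math. Phys. **366** (2019), 537–565.
12. A. Henriques and J. Tener, *Every conformal net has an associated unitary VOA*, arXiv:2507.20735.
13. A. Henriques and J. Tener, *A genus zero functorial CFT associated to the vacuum sector of a conformal net*, arXiv:2608.24437.
14. A. Henriques and J. Tener, *Integrable VOAs*, arXiv:2612.14770.
15. Y.-Z. Huang, *Differential equations and intertwining operators*, Commun. Contemp. Math. **7** (2005), 375–400.
16. Y.-Z. Huang, *$C_1$-cofiniteness and vertex tensor categories*, arXiv:2509.20737.
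17. T. Loke, "Operator algebras and conformal field theory of the discrete series representations of ${\rm Diff}(S^1)$", thesis, Cambridge 1994.
18. R. Longo, *Index of subfactors and statistics of quantum fields II*, Comm. Math. Phys. **130** (1990), 285–309.
19. A. Marín-Salvador, *The crossed braided tensor category of twisted and untwisted representations of the Heisenberg conformal net*, arXiv:2608.02574.
20. R. McRae, *Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras*, arXiv:2611.17732.
21. M. Miyamoto, *$C_1$-cofiniteness and fusion products of vertex operator algebras*, arXiv:1305.3008.
22. W. Nahm, *Quasi-rational fusion products*, Internat. J. Modern Phys. B **8** (1994), 3693–3702.
23. OpenAI, *Strongly rational unitary vertex operator algebras and conformal nets*, preprint, September 2026, github.com/openai/math.
24. S. Popa, "Classification of subfactors and their endomorphisms", C.B.M.S. lectures, A.M.S. 1995.
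25. J. Tener, *Fusion and positivity in chiral conformal field theory*, Geom. Funct. Anal. **34** (2024); arXiv:1910.08257.
26. V. Toledano Laredo, "Fusion of positive energy representations of $L{\rm Spin}_{2n}$", thesis, Cambridge 1997; arXiv:math/0409044.
27. A. Wassermann, *Operator algebras and conformal field theory III*, Invent. Math. **133** (1998), 467–538.
28. M. Weiner, *Conformal covariance and positivity of energy in charged sectors*, Comm. Math. Phys. **265** (2006), 493–506.
29. *Strong locality and sharp insertion radii for unitary vertex operator algebras*, arXiv:2612.34460.
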